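\documentclass{amsart}
\usepackage{amssymb,latexsym,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\Xo}{X^{\circ}}

\begin{document}
\title[The K\"ahler-Ricci flow on log Fano pairs]
{Exponential convergence of the K\"ahler-Ricci flow on log Fano pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{conical K\"ahler-Ricci flow, log Fano pair, K\"ahler-Einstein metric, K\"ahler-Ricci soliton}
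\thanks{AMS Mathematics Subject Classification. 53E30, 32W20, 32Q20.}

\begin{abstract}
We study the normalized K\"ahler-Ricci flow on an arbitrary log Fano pair $(X,D)$ with klt singularities. First, we show that the $H$-entropy decreases to its infimum along the flow. Second, we show that K\"ahler-Ricci solitons are exponentially stable under bounded perturbations of the potential. We then prove that, if $(X,D)$ admits a soliton, the flow converges exponentially fast to a soliton, uniformly on $X$ at the level of potentials and smoothly away from the singularities. The initial current needs no symmetry and may be any positive current whose potential $\varphi$ has $e^{-\varphi}$ integrable. This condition is also necessary. The proof does not use Perelman's estimates.
\end{abstract}

\maketitle

\section{Introduction}

On a Fano manifold the normalized K\"ahler-Ricci flow exists for all time, by a theorem of H.D. Cao \cite{Cao}, and it finds the canonical metric whenever there is one. G. Tian and X.H. Zhu \cite{TZ1,TZ2} used Perelman's estimates \cite{SeT} to prove convergence to a K\"ahler-Einstein metric, and to a K\"ahler-Ricci soliton when the initial metric is suitably invariant. After \cite{TZZZ}, the invariance assumption was removed by R. Dervan and G. Sz\'ekelyhidi \cite{DS}, using the compactness theory of X.X. Chen and B. Wang \cite{ChW}. J.W. Liu and X. Zhang \cite{LZ1} proved the convergence to a K\"ahler-Einstein metric with a cone singularity along a smooth anticanonical divisor. The purpose of this paper is to prove a convergence theorem for all log Fano pairs, which covers solitons and singular initial data and comes with a rate.

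A \emph{log Fano pair} consists of a normal projective variety $X$ of dimension $n\geq1$ and an effective $\mathbb Q$-divisor $D$ such that $(X,D)$ is klt and $-(K_X+D)$ is ample. We put $\Xo=X_{reg}\setminus\operatorname{Supp}D$. Fix $\omega_0\in2\pi c_1(-K_X-D)$, a multiple of the restriction of a Fubini-Study form. Let $\mu_0$ be the adapted probability measure \cite{BBEGZ}, so that $\Ric(\mu_0)=\omega_0+2\pi[D]$ on $X_{reg}$. Let $\cP$ be the set of bounded functions in $\PSH(X,\omega_0)$. For $\varphi\in\cP$ we write $\omega_\varphi=\omega_0+\ddb\varphi$ and, with $V=\int_X\omega_0^n$,
$$\MA(\varphi)=V^{-1}\omega_\varphi^n,\qquad L(\varphi)=-\log\int_Xe^{-\varphi}d\mu_0,\qquad \mu_\varphi=e^{L(\varphi)-\varphi}\mu_0 .$$
We consider the flow
\begin{equation}\label{KRF}
\frac{\partial\omega}{\partial t}=-\Ric(\omega)+\omega+2\pi[D],
\end{equation}
which for $\omega(t)=\omega_{\psi_t}$ we write as
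\begin{equation}\label{MAF}
\frac{\partial\psi}{\partial t}=\log\frac{\MA(\psi)}{\mu_0}+\psi .
\end{equation}
Every $\varphi\in\cP$ is the initial value of a unique bounded solution $S_t\varphi$, which is smooth on $\Xo$ for $t>0$ (see Section 3). For unbounded $\varphi\in\PSH(X,\omega_0)$ we let $S_t\varphi$ be the decreasing limit of $S_t\max(\varphi,-k)$ as $k\to\infty$. This is the maximal flow of \cite{GZ,DL}.

Let $G$ be the identity component of $\operatorname{Aut}(X,D)$. It acts on potentials on the right, $\varphi\mapsto\varphi^g$, by the rule $g^*(e^{-\varphi}\mu_0)=e^{-\varphi^g}\mu_0$. Thus $\varphi^g-\varphi\circ g$ is a smooth function depending only on $g$, and $\omega_{\varphi^g}=g^*\omega_\varphi$. If $\omega_\varphi$ is a smooth K\"ahler metric on $\Xo$, its Ricci potential is $u_\varphi=\log(\MA(\varphi)/\mu_\varphi)$. For a real function $f$ we then write
$$\nabla f=g_\varphi^{i\bar j}f_{\bar j}\,\partial_i,\qquad Z_f=\operatorname{Re}\nabla f .$$
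We call $\chi\in\cP$ a \emph{K\"ahler-Ricci soliton} if $\omega_\chi$ is a smooth K\"ahler metric on $\Xo$, $u_\chi$ is bounded, and $Z_{u_\chi}\in\Lie G$. This is the usual notion of a singular soliton (see \cite{BWN,HL}). Its one-parameter group is $\sigma_t=\exp(tZ_{u_\chi})$. The K\"ahler-Einstein metrics of \cite{BBEGZ} are the solitons with $u_\chi=0$. Our main result is the following.

\begin{thm}\label{main}
Let $(X,D)$ be a log Fano pair which admits a K\"ahler-Ricci soliton. Then there is $\lambda>0$ with the following property. Let $\varphi\in\PSH(X,\omega_0)$ satisfy
\begin{equation}\label{klt}
\int_Xe^{-\varphi}d\mu_0<\infty ,
\end{equation}
and put $\psi_t=S_t\varphi$. Then there are constants $t_0,C$ and a soliton $\chi_\infty$, with one-parameter group $\sigma_t$, such that for $t\geq t_0$ the potential $\psi_t$ is bounded on $X$, is smooth on $\Xo$, and satisfies
$$\osc_X\big(\psi_t^{\sigma_{-t}}-\chi_\infty\big)\leq Ce^{-\lambda t},\qquad \sup_{\Xo}|u_{\psi_t}|\leq C .$$
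Moreover, for every $k$ and every compact $K\subset\Xo$,
$$\|\sigma_{-t}^*\,\omega_{\psi_t}-\omega_{\chi_\infty}\|_{C^k(K)}\leq C_{k,K}\,e^{-\lambda t}.$$
If $(X,D)$ admits a K\"ahler-Einstein metric, then $\chi_\infty$ is K\"ahler-Einstein and $\sigma_t=\mathrm{id}$, so the flow itself converges.

If \eqref{klt} fails, then $S_t\varphi$ is unbounded for every $t$.
\end{thm}

The rate $\lambda$ can be any positive number below the spectral gap $\lambda_1-1$ of the soliton, defined in Section 5. Condition \eqref{klt} holds for all bounded potentials and all potentials of finite energy, and it allows positive Lelong numbers.

The proof rests on a second result, in which no soliton is assumed to exist. The $H$-entropy \cite{He} of $\varphi\in\cP$ is the relative entropy
$$H(\varphi)=\int_X\log\frac{\mu_\varphi}{\MA(\varphi)}\,d\mu_\varphi\in[0,+\infty],$$
and we put $H_{\min}=\inf_{\cP}H$.

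\begin{thm}\label{entropy}
Let $(X,D)$ be any log Fano pair and let $\varphi$ satisfy \eqref{klt}. Then $H(S_t\varphi)$ is nonincreasing for large $t$ and converges to $H_{\min}$. If $(X,D)$ admits no soliton, then $\inf_{g\in G}\osc_X(S_t\varphi)^g\to\infty$ as $t\to\infty$.
\end{thm}

The setting of \cite{LZ1} is that of a Fano manifold $X$ and $D=(1-\beta)D_0$ with $D_0\in|-K_X|$ smooth. The flow studied there becomes \eqref{KRF} once the metric and the time are multiplied by $\beta$. Liu and Zhang prove convergence in $C^\infty_{loc}(\Xo)$ and as currents, starting from a model conical metric, provided a conical K\"ahler-Einstein metric exists. In \cite{LZ2} they allow initial data with $L^p$ density, and in \cite{LZ3} they study the stability of the flow. See also \cite{CW} for nonpositive twisted first Chern class, \cite{PSSW} for the sphere with marked points, and \cite{CS} for smooth twisting forms. The method of \cite{LZ1} is to approximate $[D]$ by smooth semi-positive forms and to prove Perelman's estimates uniformly. For a general pair this is not available, since the components of $D$ need not be nef and negative coefficients appear on a resolution.

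On singular varieties the flow was constructed by J. Song and G. Tian \cite{SoT} (see also \cite{BG,GLZ}). R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi \cite{BBEGZ} proved that it converges weakly to the K\"ahler-Einstein metric when the Mabuchi functional is proper. Weak convergence to a soliton, modulo automorphisms and for torus-invariant initial data, was obtained by R. Berman and B. Berndtsson \cite{BB} in the toric case, and by R. Berman and D. Witt Nystr\"om \cite{BWN} under a properness assumption. To our knowledge, uniform convergence and smooth convergence on $\Xo$ were not known for general singular $X$, even when $D=0$ and $G$ is trivial. For Fano manifolds, the limit in Theorem \ref{entropy} is due to \cite{DS}. Very recently N. Klemyatin \cite{Kle} gave a different proof of smooth convergence without Perelman's estimates, for twisted K\"ahler-Einstein metrics on Fano manifolds and invariant initial data.

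Our overall plan is the continuity argument of \cite{TZ2,TZZZ}: join the initial metric to the soliton by a path, and combine local stability with an entropy gap. In those papers the gap comes from Perelman's estimates. We replace them by two observations. The first (Lemma \ref{stab}) is that the concavity of the flow turns locally uniform estimates on $\Xo$ into uniform estimates on $X$, with no loss in the rate. The second (Proposition \ref{geod}) is a comparison between the flow and a geodesic. It identifies the limit of $H$, and it shows that an almost minimizer of $H$ has bounded Ricci potential from above, up to a measure of small mass. The idea of comparing the flow with geodesics, and of bounding $H$ by Jensen's inequality, comes from \cite{He,DH,DS,His}. We do not prove bounds on the scalar curvature or the diameter, nor Gromov-Hausdorff convergence.

In Section 2 we derive estimates for a sequence of smooth twisted flows. In Section 3 we construct $S_t$ and establish its smoothing properties. Theorem \ref{entropy} is proved in Section 4, the stability of solitons in Section 5, and Theorem \ref{main} in Section 6. The appendix contains the proof of a Poincar\'e inequality.

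\section{The estimates for the approximating flows}

The estimates in this section are of a standard type (compare \cite{SoT,BG,GZ}). We include them because we need constants which depend only on the sup norm of the initial potential. Throughout, $\|\cdot\|$ is the sup norm and $\Delta=\tr_\omega\ddb$.

Let $U\supset\Xo$ be the set of points at which both $X$ and $\operatorname{Supp}D$ are smooth. Its complement has codimension at least $2$. Let $\pi:Y\to X$ be a log resolution obtained by blowing up centers over $X\setminus U$, and put $\theta=\pi^*\omega_0$. We identify $\PSH(X,\omega_0)$ with $\PSH(Y,\theta)$. There are a K\"ahler form $\omega_Y$ and a $\theta$-psh function $\rho_Y\leq0$, with divisorial singularities and smooth on $U$, such that $\theta+\ddb\rho_Y=\omega_Y$ away from the poles of $\rho_Y$. We can write
$$\pi^*\mu_0=e^{b^+-b^-}dV,\qquad b^\pm=\sum_ia_i^\pm\log|s_i|^2,\qquad a_i^+\geq0,\quad 0\leq a_i^-<1,$$
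where $dV$ is a smooth volume form and the $s_i$ define a simple normal crossing divisor. Since $D$ is effective, $b^+$ is smooth on $U$. The density of $\pi^*\mu_0$ lies in $L^r(dV)$ for some $r>1$. We use the following form of Ko\l odziej's estimate.

\begin{thm}[\cite{EGZ1,EGZ2,DP}]\label{kol}
Let $q>1$ and $0\leq\varepsilon\leq1$. If $h$ is a bounded $(\theta+\varepsilon\omega_Y)$-psh function with $(\theta+\varepsilon\omega_Y+\ddb h)^n\leq f\,dV$ and $\|f\|_{L^q}\leq A$, then $\osc h\leq C(q,A)$.
\end{thm}

Let $\varphi\in\cP$ with $\|\varphi\|\leq M$. By \cite{Dem2} there are numbers $\varepsilon_j\downarrow0$ and smooth functions $\varphi_j\downarrow\varphi$ on $Y$ with $\|\varphi_j\|\leq M+1$ and $\theta_j+\ddb\varphi_j>0$, where $\theta_j=\theta+\varepsilon_j\omega_Y$. Put
$$b_j^\pm=\sum_ia_i^\pm\log(|s_i|^2+\varepsilon_j^2),\qquad \mu_j=e^{b_j^+-b_j^-}dV .$$
Then $b^\pm\leq b_j^\pm\leq C$ and $\ddb b_j^\pm\geq-C\omega_Y$. The twisted flow
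\begin{equation}\label{app}
\dot\psi^j=\log\frac{(\theta_j+\ddb\psi^j)^n}{V\mu_j}+\psi^j,\qquad\psi^j_0=\varphi_j,
\end{equation}
preserves a K\"ahler class, so it has a smooth solution for all time \cite{Cao,BG}.

\begin{pro}\label{est}
Write $\psi=\psi^j$ and $\omega=\theta_j+\ddb\psi$. For every $T>0$ there is $C=C(M,T)$ such that, for $0<t\leq T$,
\begin{gather}
|\psi|\leq C,\qquad n\log t-C\leq\dot\psi\leq\frac{\psi-\varphi_j+nt}{1-e^{-t}},\label{e1}\\
\log\tr_\omega\omega_Y\leq\frac{C(1-\rho_Y)}{t}-b^+ .\label{e2}
\end{gather}
Moreover, for each $k$ there is $A_k$ such that
\begin{equation}\label{e3}
\psi^j_t\leq\varphi_k+t(A_k-b^+)\qquad\text{for }j\geq k,\ 0\leq t\leq1 .
\end{equation}
\end{pro}

\begin{proof}
By Yau's theorem we can solve $(\theta_j+\ddb h_j)^n=c_jV\mu_j$ with $\sup h_j=0$. Here $c_j\to1$, and the $h_j$ are uniformly bounded by Theorem \ref{kol}. For large $A=A(M)$ the functions $h_j\pm A(2e^t-1)$ are a supersolution and a subsolution of \eqref{app}. Hence $|\psi|\leq C$.

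Put $\square=\partial_t-\Delta$, so that $\square\dot\psi=\dot\psi$. The function $Q=(e^t-1)\dot\psi-e^t(\psi-\varphi_j)$ vanishes at $t=0$ and satisfies
$$(\square-1)Q=e^t\big(n-\tr_\omega(\theta_j+\ddb\varphi_j)\big)\leq ne^t .$$
So $Q\leq nte^t$, which is the upper bound for $\dot\psi$. Next let $Q=\dot\psi+\psi-h_j-n\log t$. By the inequality of arithmetic and geometric means,
$$\square Q=2\dot\psi-n-\frac nt+\tr_\omega(\theta_j+\ddb h_j)\geq2\dot\psi-n-\frac nt+C^{-1}e^{-\dot\psi/n}.$$
The minimum of $Q$ is attained at a positive time, and there $e^{-\dot\psi/n}\leq C/t$. Thus $Q\geq-C$, which completes \eqref{e1}.

We have $\partial_t\omega=-\Ric(\omega)+\omega+\eta_j$, where
$$\eta_j=\Ric(dV)-\theta_j-\ddb b_j^++\ddb b_j^- .$$
For large $C$ the form $\alpha=C\omega_Y+\ddb b_j^+$ is semi-positive and $-\eta_j\leq\alpha$. Write $\tau=\tr_\omega\omega_Y$. The Chern-Lu inequality gives
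$$\square\log\tau\leq C\tau-\tau^{-1}\langle\eta_j,\omega_Y\rangle_\omega\leq C\tau+\tr_\omega\alpha ,$$
and therefore $\square(\log\tau+b_j^+)\leq C\tau$. Also $\square(\psi-\rho_Y)\geq\dot\psi-n+\tau$. So for large $A$ the function $Q=t(\log\tau+b_j^+)-A(\psi-\rho_Y)$ satisfies
$$\square Q\leq-\tau+C(1+|\log t|).$$
It tends to $-\infty$ at the poles of $\rho_Y$. At its maximum either $t=0$ or $\tau\leq C(1+|\log t|)$. In both cases $Q\leq C$, and \eqref{e2} follows.

Finally, suppose that $\psi^j-\varphi_k-t(A_k-b_j^+)$ has a positive maximum on $Y\times[0,1]$. It occurs at a positive time, and there $\dot\psi\geq A_k-b_j^+$ and $\omega\leq C_k\omega_Y$. By \eqref{app}, the second inequality gives $\dot\psi\leq C_k'-b_j^+$. This is impossible if $A_k>C_k'$, which proves \eqref{e3}.
\end{proof}

On compact subsets of $\Xo\times(0,T]$, \eqref{e2} bounds $\omega$ from below and \eqref{e1} bounds $\omega^n$ from above. So $\omega$ is uniformly equivalent to $\omega_0$ there. By the interior parabolic Evans-Krylov and Schauder estimates (see \cite{BG}), for compact $K\subset\Xo$ and $0<a<T$,
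\begin{equation}\label{e4}
\|\psi^j\|_{C^k(K\times[a,T])}\leq C(M,K,k,a,T).
\end{equation}

\section{The long-time solution and its smoothing properties}

Choose sections $s_1',\dots,s_N'$ of a multiple of $-(K_X+D)$ whose common zero set is $X\setminus\Xo$, and put $\rho=c\log\sum|s_i'|^2-C$. For small $c>0$ and large $C$, the function $\rho$ is $\omega_0$-psh, is smooth on $\Xo$, tends to $-\infty$ along $X\setminus\Xo$, and satisfies
$$\rho\leq-1,\qquad\int_Xe^{-2\rho}d\mu_0<\infty .$$
We write $\rho_k=\max(\rho,-k)$. A bounded $\omega_0$-psh function on $\Xo$ extends uniquely to an element of $\cP$, and inequalities between such functions extend from $\Xo$ to $X$.

A \emph{subsolution} is an upper semicontinuous function $w$ on $\Xo\times[0,\infty)$, bounded on finite time intervals, which for $t>0$ is smooth and satisfies $\omega_{w_t}>0$ and $\dot w\leq\log(\MA(w)/\mu_0)+w$. A \emph{solution starting from} $\varphi\in\cP$ is a subsolution $\psi$ with $\psi_0=\varphi$ such that \eqref{MAF} holds for $t>0$, $\dot\psi$ is bounded on $\Xo\times[a,T]$ whenever $0<a<T$, and $\limsup_{t\to0}\sup(\varphi-\psi_t)\leq0$. The flow constructed in \cite{LZ1} is a solution in this sense.

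\begin{thm}\label{flow}
Each $\varphi\in\cP$ is the initial value of a unique solution $\psi_t=S_t\varphi$. It satisfies \eqref{e1} (with $\varphi$ in place of $\varphi_j$), \eqref{e2} and \eqref{e4} on $\Xo$. Every subsolution $w$ with $w_0\leq\varphi$ satisfies $w_t\leq S_t\varphi$. Furthermore:
\begin{enumerate}
\item $S_t$ preserves order and $S_t(\varphi+c)=S_t\varphi+ce^t$, so $\|S_t\varphi-S_t\varphi'\|\leq e^t\|\varphi-\varphi'\|$;
\item $S_{t+s}=S_tS_s$, and $S_t(\varphi^g)=(S_t\varphi)^g$ for $g\in G$;
\item $S_t((1-s)\varphi+s\varphi')\geq(1-s)S_t\varphi+sS_t\varphi'$ for $0\leq s\leq1$;
\item if $\varphi_k\downarrow\varphi$ in $\cP$, then $S_t\varphi_k\downarrow S_t\varphi$.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{e4}, a subsequence of $\psi^j$ converges in $C^\infty_{loc}(\Xo\times(0,\infty))$. The limit satisfies the stated estimates. Integrating the lower bound for $\dot\psi^j$ gives $\psi_t\geq\varphi-o(1)$, and \eqref{e3} gives upper semicontinuity at $t=0$. So the limit is a solution.

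Now let $\psi$ be any solution starting from $\varphi$ and let $w$ be a subsolution with $w_0\leq\varphi$. Fix $a,T,\delta>0$, put $\psi'_t=\psi_{t+a}$, and consider on $\Xo\times[0,T]$
$$Q=e^{-t}(w-\psi')+\delta(\rho-\psi')-A\delta t,\qquad A=n+1+\sup|\dot\psi'| .$$
This function attains its maximum. If it does so at a positive time, then at that point $\omega_w\leq(1+\delta e^t)\omega_{\psi'}$, and so
$$0\leq\partial_tQ\leq ne^{-t}\log(1+\delta e^t)-\delta\dot\psi'-A\delta<0 .$$
Hence the maximum is at $t=0$. Letting $\delta\to0$ gives $w_t-\psi_{t+a}\leq e^t\sup(\varphi-\psi_a)$, and letting $a\to0$ gives $w_t\leq\psi_t$.

Uniqueness, (1) and (2) follow. By the concavity of $\log\det$, a convex combination of solutions is a subsolution, which gives (3). In (4), the decreasing limit of $S_t\varphi_k$ is at least $S_t\varphi$. By \eqref{e2} and \eqref{e4} it is a subsolution with initial value $\varphi$, so it equals $S_t\varphi$.
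\end{proof}

Since the density of $\pi^*\mu_0$ is in $L^r$, H\"older's inequality has the following consequence.
\begin{equation}\label{holder}
\begin{gathered}
\text{If $p'>p>0$ and $\textstyle\int e^{-p'\varphi}d\mu_0\leq A$, then the density of $e^{-p\varphi}\pi^*\mu_0$}\\
\text{is bounded in $L^q(dV)$, with $q>1$ and the bound depending only on $p,p',A$.}
\end{gathered}
\end{equation}
The next lemma is a version of the smoothing estimate of Guedj and Zeriahi \cite{GZ}.

\begin{lem}\label{smooth}
Let $T>0$ and $p'>(1-e^{-T})^{-1}$. If $\varphi\in\cP$ satisfies $\sup\varphi\leq A$ and $\int e^{-p'\varphi}d\mu_0\leq A$, then $\|S_T\varphi\|\leq C(T,p',A)$.
\end{lem}

\begin{proof}
Put $p=(1-e^{-T})^{-1}>1$ and $\psi=S_T\varphi$. We have $\psi\leq S_TA\leq C$. By \eqref{MAF} and the upper bound for $\dot\psi$ in \eqref{e1},
$$\MA(\psi)\leq e^{npT}e^{(p-1)\psi}e^{-p\varphi}\mu_0 .$$
By \eqref{holder} and Theorem \ref{kol}, $\osc\psi\leq C$. Integrating the same inequality gives $\sup\psi\geq-C$.
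\end{proof}

Since $2>(1-e^{-1})^{-1}$, the functions $S_1\rho_k$ are bounded uniformly in $k$. This leads to the estimate which lets us ignore the singular set.

\begin{lem}\label{stab}
Let $\varphi,\varphi'\in\cP$ with $\|\varphi\|,\|\varphi'\|\leq M$, and let $\eta>0$. If $|\varphi-\varphi'|\leq\eta|\rho|$ on $\Xo$, then
$$\|S_1\varphi-S_1\varphi'\|\leq C(M)\,\eta .$$
\end{lem}

\begin{proof}
We may assume $\eta\leq1$. As $\varphi-\varphi'$ is bounded, for large $k$ we have
$$\varphi\geq\varphi'+\eta\rho_k\geq(1-\eta)\varphi'+\eta\rho_k-\eta M .$$
By Theorem \ref{flow},
$$S_1\varphi\geq(1-\eta)S_1\varphi'+\eta S_1\rho_k-e\eta M\geq S_1\varphi'-C(M)\eta .$$
Now exchange $\varphi$ and $\varphi'$.
\end{proof}

We shall use this together with \eqref{e4} in the following form.

\begin{lem}\label{compact}
Let $\varphi_j$ be uniformly bounded in $\cP$. A subsequence of $S_t\varphi_j$ converges in $C^\infty_{loc}(\Xo\times(0,\infty))$ to a function $\psi$ with $\psi_{a+t}=S_t\psi_a$ for $a>0$. Along this subsequence $H(S_t\varphi_j)\to H(\psi_t)$ for $t>0$, and $S_t\varphi_j\to\psi_t$ uniformly on $X$ for $t>1$.
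\end{lem}

\begin{proof}
The first assertion follows from \eqref{e1}, \eqref{e2}, \eqref{e4} and uniqueness. Along any solution
\begin{equation}\label{uH}
u_{\psi_t}=\dot\psi_t-L(\psi_t),\qquad H(\psi_t)=L(\psi_t)-\int_X\dot\psi_t\,d\mu_{\psi_t},
\end{equation}
so $H$ converges by dominated convergence. For $t>1$, the functions $S_{t-1}\varphi_j-\psi_{t-1}$ are bounded and tend to $0$ locally uniformly on $\Xo$. So for each $\eta>0$ they are eventually bounded by $\eta|\rho|$, and Lemma \ref{stab} applies.
\end{proof}

Integrability also propagates backward in time.

\begin{lem}\label{back}
Let $\psi$ be a solution, let $p:[0,T]\to[1,\infty)$ satisfy $\dot p=p(p-1)$, and put $N(t)=\log\int e^{-p(t)\psi_t}d\mu_0$. Then $N(T)\geq N(0)\exp\int_0^Tp\,dt$.
\end{lem}

\begin{proof}
The function $N$ is continuous on $[0,T]$. For $t>0$, let $\nu$ be the probability measure $e^{-p\psi-N}\mu_0$. Then $\dot\psi=\log(\MA(\psi)/\nu)-(p-1)\psi-N$. By Jensen's inequality,
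$$\dot N=-p\int\dot\psi\,d\nu-\dot p\int\psi\,d\nu=pN-p\int\log\frac{\MA(\psi)}{\nu}\,d\nu\geq pN .\qedhere$$
\end{proof}

\begin{pro}\label{sing}
Let $\varphi\in\PSH(X,\omega_0)$. If \eqref{klt} holds, there is $T$ such that $S_T\varphi\in\cP$ and $S_{T+t}\varphi=S_t(S_T\varphi)$ for $t\geq0$. Otherwise $S_t\varphi$ is unbounded for every $t$.
\end{pro}

\begin{proof}
Put $\varphi_k=\max(\varphi,-k)$. The strong openness theorem \cite{GuZ} says that if $F$ is holomorphic, $v$ is psh and $|F|^2e^{-v}$ is integrable near a point, then so is $|F|^2e^{-p'v}$ for some $p'>1$. Locally on $Y$, the density of $\pi^*\mu_0$ has the form $|F|^2e^{-v}$ up to a smooth positive factor. So \eqref{klt} implies $\int e^{-p'\varphi}d\mu_0<\infty$ for some $p'>1$. By Lemma \ref{smooth}, for large $T$ the functions $S_T\varphi_k$ are uniformly bounded. The first claim now follows from Theorem \ref{flow}(4).

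Lemma \ref{back} with $p\equiv1$ gives $L(S_t\varphi_k)\leq e^tL(\varphi_k)$. If \eqref{klt} fails, the right side tends to $-\infty$, so $S_t\varphi$ is not bounded from below.
\end{proof}

\section{The entropy along the flow}

We begin with the weighted Poincar\'e inequality and its case of equality. The argument is of the kind used in \cite{Ber,BBEGZ}, and we give it in the appendix.

\begin{lem}\label{poin}
Let $\varphi\in S_t(\cP)$ for some $t>0$. Let $f$ be a bounded smooth real function on $\Xo$ with $\int f\,d\mu_\varphi=0$. Then
$$\int f^2d\mu_\varphi\leq\int|\partial f|^2_{\omega_\varphi}d\mu_\varphi .$$
If equality holds, then $Z_f\in\Lie G$.
\end{lem}

\begin{lem}\label{orbit}
Let $\chi\in\cP$ be such that $\omega_\chi$ is a smooth K\"ahler metric on $\Xo$. Let $f$ be a bounded smooth real function on $\Xo$ with $Z_f\in\Lie G$, and put $\tau_s=\exp(sZ_f)$. Then
\begin{equation}\label{orb}
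\chi^{\tau_s}=\chi+\int_0^sf\circ\tau_r\,dr-s\int f\,d\mu_\chi .
\end{equation}
In particular, if $\chi$ is a soliton and its additive constant is fixed by $L(\chi)=H(\chi)$, then $S_t\chi=\chi^{\sigma_t}$.
\end{lem}

\begin{proof}
The Lie derivative of $\omega_\chi$ along $Z_f$ is $\ddb f$. So $\chi^{\tau_s}-\chi-\int_0^sf\circ\tau_r\,dr$ is bounded and pluriharmonic on $\Xo$, and hence is a constant $c(s)$. The function $c$ is additive, thus linear. Differentiating $L(\chi^{\tau_s})=L(\chi)$ at $s=0$ gives \eqref{orb}. For a soliton, \eqref{orb} gives
$$\partial_t\chi^{\sigma_t}=u_\chi\circ\sigma_t+H(\chi)=u_{\chi^{\sigma_t}}+L(\chi^{\sigma_t}),$$
which is \eqref{MAF}.
\end{proof}

\begin{pro}\label{mono}
Along every solution, for $t>0$, the function $H(\psi_t)$ is nonincreasing and
\begin{equation}\label{dL}
\frac d{dt}L(\psi_t)=L(\psi_t)-H(\psi_t).
\end{equation}
If $H(\psi_t)$ is constant on an interval, then $\psi_t$ is a soliton for almost every $t$ in that interval.
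\end{pro}

\begin{proof}
Equation \eqref{dL} follows from \eqref{uH}. Let $\zeta_k=\zeta(\rho/k)$, where $\zeta$ is smooth, $0\leq\zeta\leq1$, $\zeta=1$ on $[-1,0]$ and $\zeta=0$ on $(-\infty,-2]$. Then $\zeta_k$ has compact support in $\Xo$. Integration by parts for bounded $\omega_0$-psh functions gives, uniformly in $t$,
\begin{equation}\label{cut}
\int|\partial\zeta_k|^2\MA(\psi_t)\leq\frac C{k^2}\int(-\rho_{2k})\,\ddb\rho_{2k}\wedge\omega_{\psi_t}^{n-1}\leq\frac Ck .
\end{equation}
We have $\ddot\psi=\Delta\dot\psi+\dot\psi$ and $e^{-\psi}\mu_0=e^{-\dot\psi}\MA(\psi)$. Hence
$$\frac d{dt}\int\zeta_k^2\,\dot\psi\,e^{-\psi}d\mu_0=\int\Big(\zeta_k^2\big(|\partial\dot\psi|^2+\dot\psi-\dot\psi^2\big)-2\zeta_k\operatorname{Re}\langle\partial\zeta_k,\partial\dot\psi\rangle\Big)e^{-\psi}d\mu_0 .$$
Integrate over $[a,b]\subset(0,\infty)$, where $\psi$ and $\dot\psi$ are bounded. By \eqref{cut} and the Cauchy-Schwarz inequality, $\int_a^b\int\zeta_k^2|\partial\dot\psi|^2e^{-\psi}d\mu_0\,dt$ is bounded in $k$. The integral of the last term therefore tends to $0$, and the identity holds with $\zeta_k$ replaced by $1$. Together with \eqref{uH}, this shows that $H(\psi_t)$ is locally absolutely continuous, with
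$$\frac d{dt}H(\psi_t)=\int f_t^2\,d\mu_{\psi_t}-\int|\partial f_t|^2d\mu_{\psi_t},\qquad f_t=\dot\psi_t-\int\dot\psi_t\,d\mu_{\psi_t}.$$
Since $f_t-u_{\psi_t}$ is constant, the remaining claims follow from Lemma \ref{poin}.
\end{proof}

For the next step we recall three facts about $\cP$. Let $E$ be the Monge-Amp\`ere energy, and let $P(\varphi,\varphi')\in\cP$ be the largest $\omega_0$-psh function below $\min(\varphi,\varphi')$.

(a) We have $\int(\varphi-\varphi')\MA(\varphi)\leq E(\varphi)-E(\varphi')\leq\int(\varphi-\varphi')\MA(\varphi')$. Also, $R=P(\varphi,\varphi')$ satisfies (see \cite{DDL2})
$$\MA(R)\leq\mathbf 1_{\{R=\varphi\}}\MA(\varphi)+\mathbf 1_{\{R=\varphi'\}}\MA(\varphi').$$

(b) The weak geodesic $(\gamma_s)_{0\leq s\leq T}$ from $\varphi$ to $\varphi'$ is the largest subgeodesic with boundary values at most $\varphi$ and $\varphi'$. It attains these boundary values, it is convex in $s$, and it satisfies $\|\gamma_s-\gamma_{s'}\|\leq|s-s'|\,\|\varphi-\varphi'\|/T$. The function $E(\gamma_s)$ is affine (see \cite{Ber,DDL1}).

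(c) The function $L(\gamma_s)$ is convex (Berndtsson's theorem, see \cite{Ber,BBEGZ}).

\begin{pro}\label{geod}
Let $\psi_t=S_t\psi_0$ with $\psi_0\in S_1(\cP)$, and let $\varphi\in\cP$. There is a constant $C$ such that for every $T>0$ there is a bounded Borel function $w$ on $X$ with
\begin{gather}
\int e^{-w}\MA(\varphi)\leq1,\label{g1}\\
\int w\,d\mu_\varphi\leq-\frac1T\int_0^TH(\psi_t)\,dt+\frac CT,\qquad\|w\|\leq\sup_{0\leq t\leq T}\|u_{\psi_t}\|+\frac CT .\label{g2}
\end{gather}
\end{pro}

\begin{proof}
Write $u_t=u_{\psi_t}$. Put $\Phi_t=\psi_t+c-\int_0^tL(\psi_s)\,ds$, with $c$ so large that $\Phi_0\geq\varphi$. Then
$$\dot\Phi_t=u_t,\qquad\int e^{-u_t}\MA(\Phi_t)=1,\qquad\frac d{dt}L(\Phi_t)=-H(\psi_t).$$
Let $(\gamma_s)_{0\leq s\leq T}$ be the weak geodesic from $\varphi$ to $\Phi_T$, and put $w=\lim_{s\downarrow0}(\gamma_s-\varphi)/s$. By (b), $\|w\|\leq\|\Phi_T-\varphi\|/T$. By (c), $\int w\,d\mu_\varphi\leq(L(\Phi_T)-L(\varphi))/T$. This proves \eqref{g2}.

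To prove \eqref{g1}, fix $a\in\mathbb R$ and put $R_t=P(\varphi,\Phi_t-at)$, so that $R_0=\varphi$. We estimate $E(\varphi)-E(R_T)$ from both sides.

Let $t<t'$. On $\{R_{t'}=\varphi\}$ we have $R_t\leq R_{t'}$. On $\{R_{t'}=\Phi_{t'}-at'\}$ we have $R_t-R_{t'}\leq a(t'-t)-(\Phi_{t'}-\Phi_t)$. So (a) gives
$$E(R_t)-E(R_{t'})\leq\int(R_t-R_{t'})_+\MA(R_{t'})\leq\int\Big(\int_t^{t'}(a-u_s)\,ds\Big)_+\MA(\Phi_{t'}).$$
Sum over a partition of $[0,T]$ and refine it. The function $u_t$ and the density $\MA(\Phi_t)/\mu_0$ are bounded and are continuous in $t$ on $\Xo$. By dominated convergence,
\begin{equation}\label{g3}
E(\varphi)-E(R_T)\leq\int_0^T\!\!\int(a-u_t)_+\MA(\Phi_t)\,dt .
\end{equation}

Now let $\gamma'_s$ be the weak geodesic from $\varphi$ to $R_T$. By convexity $\gamma'_s\leq\varphi$, and by the maximality of $\gamma$ we have $\gamma'_s+as\leq\gamma_s$. So (a) and (b) give
$$\frac{E(R_T)-E(\varphi)}T=\frac{E(\gamma'_s)-E(\varphi)}s\leq\int\min\Big(0,\frac{\gamma_s-\varphi}s-a\Big)\MA(\varphi).$$
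Letting $s\to0$ and using \eqref{g3}, we obtain
$$\int(a-w)_+\MA(\varphi)\leq\frac1T\int_0^T\!\!\int(a-u_t)_+\MA(\Phi_t)\,dt .$$
Multiply by $e^{-a}$ and integrate over $a\in\mathbb R$. Since $\int_{\mathbb R}(a-x)_+e^{-a}da=e^{-x}$, this is \eqref{g1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
By Proposition \ref{sing} and a shift of time, we may assume that the flow $\psi_t$ is as in Proposition \ref{geod}. By Proposition \ref{mono}, $H(\psi_t)$ decreases to a limit $H_\infty\geq H_{\min}$. Let $\varphi'\in\cP$ have finite entropy, and apply Proposition \ref{geod} to $\varphi'$. By \eqref{g1} and Jensen's inequality,
$$0\leq\int\log\frac{\mu_{\varphi'}}{e^{-w}\MA(\varphi')}\,d\mu_{\varphi'}=H(\varphi')+\int w\,d\mu_{\varphi'}\leq H(\varphi')-H_\infty+\frac CT .$$
Letting $T\to\infty$ gives $H_\infty=H_{\min}$.

Suppose that $\psi_{t_j}^{g_j}+c_j$ is uniformly bounded for some $t_j\to\infty$, $g_j\in G$ and $c_j\in\mathbb R$. The entropy is invariant under $G$ and under adding constants. So Lemma \ref{compact} produces a solution with $H\equiv H_{\min}$, and by Proposition \ref{mono} there is a soliton.
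\end{proof}

\section{The stability of K\"ahler-Ricci solitons}

From now on we fix a soliton $\chi$ with $L(\chi)=H(\chi)$, and write $u=u_\chi$, $\mu=\mu_\chi$ and $\sigma_t=\exp(tZ_u)$. The modified flow
$$\tilde S_t\varphi=(S_t\varphi)^{\sigma_{-t}}$$
is a semigroup which fixes $\chi$. Subtracting the equations for $\tilde S_t\varphi$ and $\chi$, we see that $v=\tilde S_t\varphi-\chi$ satisfies
\begin{equation}\label{diff}
\dot v=\int_0^1\Delta_{\omega_{\chi+sv}}v\,ds-Z_uv+v .
\end{equation}
The linearization at $\chi$ is thus $\dot v=\Delta_\mu v+v$, where $\Delta_\mu=\Delta_{\omega_\chi}-Z_u$ is the Laplacian of the weighted manifold $(\Xo,\omega_\chi,\mu)$.

Let $P_t$ be the Dirichlet heat semigroup of $\Delta_\mu$ (see \cite{Gri}). It is self-adjoint on $L^2(\mu)$ and is a contraction on the space $C_b$ of bounded continuous functions on $\Xo$. For $v\in C_b$, the function $P_tv$ is a smooth solution of the heat equation for $t>0$ and is continuous up to $t=0$.

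\begin{lem}\label{lin}
For $v\in C_b$, $P_tv$ is the only solution of the heat equation with initial value $v$ which is bounded on finite time intervals. The operator $P_2:C_b\to C_b$ is compact.
\end{lem}

\begin{proof}
Put $\chi_t=\chi^{\sigma_t}$ and $\Delta_t=\Delta_{\omega_{\chi_t}}$. A function $v_t$ solves the heat equation if and only if $\hat v_t=e^tv_t\circ\sigma_t$ solves $(\partial_t-\Delta_t-1)\hat v=0$. This operator satisfies the following maximum principle. Let $W$ be bounded and upper semicontinuous on $\Xo\times[0,T]$ and smooth for $t>0$. If $(\partial_t-\Delta_t-1)W\leq0$ and $W_0\leq0$, then $W\leq0$. Indeed, $(\partial_t-\Delta_t)(\rho-\chi_t)\leq n+\|\dot\chi_t\|<A$ for some constant $A$. So $e^{-t}W+\delta(\rho-\chi_t-At)$ attains its maximum at $t=0$, and we let $\delta\to0$. This proves uniqueness.

Suppose that $v\in C_b$ and $|v|\leq\eta|\rho|$. Then $|v|\leq\eta|\rho_k|$ for large $k$. By the concavity of $\log\det$, the function $r_t=S_t\rho_k-\chi_t$ satisfies $(\partial_t-\Delta_t-1)r\leq0$. Apply the maximum principle to $W=\eta(r_t-e^t\|\chi\|)\pm\hat v_t$, where $v_t=P_tv$. Since $S_1\rho_k$ is bounded uniformly in $k$, we get
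\begin{equation}\label{linstab}
\|P_1v\|\leq C\eta .
\end{equation}
If $v_j$ is bounded in $C_b$, then by interior estimates a subsequence of $P_1v_j$ converges locally uniformly on $\Xo$. Along this subsequence, for each $\eta>0$ we have $|P_1v_j-P_1v_l|\leq\eta|\rho|$ for large $j,l$. By \eqref{linstab}, $P_2v_j$ is a Cauchy sequence.
\end{proof}

Let $\cK$ be the space of bounded smooth real functions $f$ with $\Delta_\mu f=-f$. Let $\lambda_1$ be the infimum of the numbers $\kappa>1$ for which $\Delta_\mu f=-\kappa f$ has a nonzero bounded solution, with $\lambda_1=\infty$ if there is none.

\begin{lem}\label{spec}
The space $\cK$ is finite dimensional and $\lambda_1>1$. If $f\in\cK$, then $\int f\,d\mu=0$, $Z_f\in\Lie G$, and $Z_f$ commutes with $Z_u$. For $0<\lambda'<\lambda_1-1$ there is $C$ such that for every $v\in C_b$ there are $c\in\mathbb R$ and $f\in\cK$ with
$$\|f\|\leq C\|v\|,\qquad\|e^tP_tv-ce^t-f\|\leq Ce^{-\lambda't}\|v\|\quad(t\geq0).$$
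\end{lem}

\begin{proof}
The operator $P_2$ is compact on $C_b$, and it is symmetric and nonnegative for the inner product of $L^2(\mu)$. So its nonzero spectrum on $C_b$ consists of isolated positive eigenvalues of finite multiplicity, without Jordan blocks. By the spectral theorem, an eigenfunction $f$ with eigenvalue $e^{-2\kappa}$ lies in the domain of the Dirichlet Laplacian and satisfies
$$\Delta_\mu f=-\kappa f,\qquad\int|\partial f|^2d\mu=\kappa\int f^2d\mu .$$
Conversely, by Lemma \ref{lin}, a bounded solution of $\Delta_\mu f=-\kappa f$ satisfies $P_tf=e^{-\kappa t}f$. In particular $P_t1=1$.

If $\kappa=0$, then $f$ is constant. Otherwise $\int f\,d\mu=0$. In that case Lemma \ref{poin} gives $\kappa\geq1$, and $Z_f\in\Lie G$ when $\kappa=1$. The Riesz decomposition of $P_2$ therefore has the form $C_b=\mathbb R\oplus\cK\oplus\mathcal W$, where $\mathcal W$ is closed and invariant and $P_2|_{\mathcal W}$ has spectral radius $e^{-2\lambda_1}<e^{-2}$. This gives the estimate.

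Let $f\in\cK$. The vector field $JZ_f\in\Lie G$ is Hamiltonian for $\omega_\chi$. Its flow preserves $\omega_\chi$, so it changes $\chi$ only by constants and preserves $u$. Hence $J[Z_f,Z_u]=[JZ_f,Z_u]=0$.
\end{proof}

Fix $0<\lambda<\lambda_1-1$, and write $\|f\|_*=\frac12\osc f=\inf_c\|f-c\|$. We pass from the linear estimate to the nonlinear one by the usual blow-up argument, with Lemma \ref{stab} controlling the singular set.

\begin{pro}\label{contr}
There are $T_1,\delta_0,C_1>0$ with the following property. If $\varphi\in\cP$ and $\varepsilon=\|\varphi-\chi\|_*<\delta_0$, then there is $f\in\cK$ with $\|f\|\leq C_1\varepsilon$ and
$$\|\tilde S_{T_1}\varphi-\chi^{\exp Z_f}\|_*\leq e^{-\lambda T_1}\varepsilon .$$
\end{pro}

\begin{proof}
Fix $\lambda'\in(\lambda,\lambda_1-1)$. By Lemmas \ref{lin} and \ref{spec} there is $C_1$ such that every smooth solution of $\dot v=\Delta_\mu v+v$ on $\Xo\times(0,\infty)$ with $|v_t|\leq e^t$ satisfies
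\begin{equation}\label{dec}
\|v_t-ce^t-f\|\leq C_1e^{-\lambda't}\quad(t\geq1)
\end{equation}
for some $c\in\mathbb R$ and some $f\in\cK$ with $\|f\|\leq C_1$. Let $C_2$ be the constant of Lemma \ref{stab} for $M=\|\chi\|+1$. Choose $T\geq1$ with $2C_1C_2e^{-\lambda'T}\leq e^{-\lambda(T+1)}$, and put $T_1=T+1$.

Suppose that no $\delta_0$ works. After adding constants, we obtain counterexamples $\varphi_j$ with $\varepsilon_j=\|\varphi_j-\chi\|=\|\varphi_j-\chi\|_*\to0$ and $\varepsilon_j>0$. The functions $v^j_t=(\tilde S_t\varphi_j-\chi)/\varepsilon_j$ satisfy $|v^j_t|\leq e^t$. By \eqref{e4}, $\tilde S_t\varphi_j\to\chi$ in $C^\infty_{loc}(\Xo\times(0,\infty))$. So by \eqref{diff} and the Schauder estimates, a subsequence of $v^j$ converges in $C^\infty_{loc}$ to a solution $v$ of $\dot v=\Delta_\mu v+v$ with $|v_t|\leq e^t$. Take $c$ and $f$ as in \eqref{dec}, and put
$$\chi_j=\chi^{\exp(\varepsilon_jZ_f)}+\varepsilon_jce^T .$$
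By \eqref{orb}, the functions $(\tilde S_T\varphi_j-\chi_j)/\varepsilon_j$ are uniformly bounded and converge locally uniformly on $\Xo$ to $v_T-ce^T-f$. Since $|\rho|\geq1$ and $|\rho|\to\infty$ along $X\setminus\Xo$, for large $j$ we have
$$|\tilde S_T\varphi_j-\chi_j|\leq2C_1e^{-\lambda'T}\varepsilon_j|\rho|\quad\text{on }\Xo .$$
For large $j$, both $\tilde S_T\varphi_j$ and $\chi_j$ have norm at most $M$. Lemma \ref{stab} then gives
$$\|\tilde S_{T_1}\varphi_j-\tilde S_1\chi_j\|\leq e^{-\lambda T_1}\varepsilon_j .$$
As $Z_f$ commutes with $Z_u$, the function $\tilde S_1\chi_j$ differs from $\chi^{\exp(\varepsilon_jZ_f)}$ by a constant. So $\varphi_j$ satisfies the conclusion with $\varepsilon_jf$, which is a contradiction.
\end{proof}

Define the distance to the orbit of $\chi$ by
$$d(\varphi)=\inf_{g\in G}\|\varphi^g-\chi\|_* .$$
It is $G$-invariant and $1$-Lipschitz for $\|\cdot\|_*$. Proposition \ref{contr} implies that
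\begin{equation}\label{dcontr}
d(S_{T_1}\varphi)\leq e^{-\lambda T_1}d(\varphi)\qquad\text{whenever }d(\varphi)<\delta_0 .
\end{equation}

\begin{thm}\label{local}
If $\varphi\in\cP$ and $d(\varphi)<\delta_0$, then there are $g\in G$ and $C$ such that $\|S_t\varphi-S_t(\chi^g)\|_*\leq Ce^{-\lambda t}$ for all $t\geq0$.
\end{thm}

\begin{proof}
By equivariance we may assume $\|\varphi-\chi\|_*<\delta_0$. Put $\varphi_0=\varphi$. Given $\varphi_k$, take $f_k$ from Proposition \ref{contr}, and put $g_k=\exp Z_{f_k}$ and $\varphi_{k+1}=(\tilde S_{T_1}\varphi_k)^{g_k^{-1}}$. By induction,
$$\|\varphi_k-\chi\|_*\leq\delta_0e^{-\lambda kT_1},\qquad\|f_k\|\leq C_1\delta_0e^{-\lambda kT_1}.$$
The $g_k$ commute with $\sigma_t$. So $\tilde S_{kT_1}\varphi=\varphi_k^{h_k}$, where $h_k=g_{k-1}\cdots g_0$. Since $\cK$ is finite dimensional and $\sum\|f_k\|<\infty$, the $h_k$ converge to some $g\in G$ which commutes with $\sigma_t$. By \eqref{orb},
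$$\|\chi^{h_{k+1}}-\chi^{h_k}\|=\|\chi^{g_k}-\chi\|\leq\|f_k\| .$$
Hence $\|\tilde S_{kT_1}\varphi-\chi^g\|_*\leq Ce^{-\lambda kT_1}$. As $\tilde S_t$ fixes $\chi^g$, this is the claim for $t=kT_1$. Theorem \ref{flow}(1) extends it to all $t$.
\end{proof}

\section{The convergence of the flow}

We keep the notation of Section 5. It remains to show that every flow enters the set $\{d<\delta_0\}$. The entropy is constant along $S_t\chi$, so Theorem \ref{entropy} gives $H(\chi)=H_{\min}$. We first describe the almost minimizers of $H$.

\begin{lem}\label{almost}
Let $B=2e^{\|u\|+1}$. If $\varphi\in\cP$ and $H(\varphi)<H_{\min}+\varepsilon$, then
$$\MA(\varphi)\leq B\mu_\varphi+\nu$$
for a positive measure $\nu$ of mass at most $B\varepsilon$.
\end{lem}

\begin{proof}
Apply Proposition \ref{geod} to the flow $\chi^{\sigma_t}$, with $T$ large. We obtain $w$ with $\|w\|\leq\|u\|+1$ such that $m=e^{-w}\MA(\varphi)$ has mass at most $1$ and
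$$\int\log\frac{\mu_\varphi}m\,d\mu_\varphi=H(\varphi)+\int w\,d\mu_\varphi<\varepsilon .$$
Let $x$ and $y$ be the densities of $\mu_\varphi$ and $m$ with respect to $\mu_\varphi+m$. Integrating the inequality $x\log(x/y)\geq(\sqrt x-\sqrt y)^2+x-y$ shows that $(\sqrt x-\sqrt y)^2$ has integral less than $\varepsilon$. Now use $y\leq2x+2(\sqrt x-\sqrt y)^2$ and $\MA(\varphi)\leq e^{\|u\|+1}m$.
\end{proof}

\begin{lem}\label{bdd}
Let $\varphi_j\in\cP$ and $p>1$. Suppose that $L(\varphi_j)$ and $\int e^{-p\varphi_j}d\mu_0$ are bounded and that $H(\varphi_j)\to H_{\min}$. Then a subsequence of $S_1\varphi_j$ is uniformly bounded.
\end{lem}

\begin{proof}
As $L(\varphi_j)$ is bounded below, so is $\sup\varphi_j$. Suppose that $\sup\varphi_j\to+\infty$ along a subsequence. The functions $\varphi_j-\sup\varphi_j$ form a relatively compact set in $L^1(Y)$, so $e^{-\varphi_j}\to0$ in $\mu_0$-measure. These functions are bounded in $L^p(\mu_0)$, hence $L(\varphi_j)\to+\infty$, a contradiction. So $\sup\varphi_j$ is bounded, and we may assume that $\varphi_j\to\varphi$ in $L^1(Y)$ with $\varphi\in\PSH(Y,\theta)$.

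We claim that $\varphi$ is bounded. By Lemma \ref{almost} and \eqref{holder},
$$\MA(\varphi_j)\leq F_j\,dV+\nu_j,$$
where $F_j$ is bounded in $L^q(dV)$ for some $q>1$ and $\nu_j(Y)\to0$. We run Ko\l odziej's iteration with this error term. Put $v_j=\varphi_j-\sup\varphi_j$, and let $\Capa$ be the normalized Monge-Amp\`ere capacity of $(Y,\theta)$. By \cite{EGZ1}, for $s>0$, $0<\tau\leq1$ and Borel sets $\Omega$,
$$\tau^n\Capa\{v_j<-s-\tau\}\leq\int_{\{v_j<-s\}}\MA(v_j),\qquad\int_\Omega F\,dV\leq C_q\|F\|_{L^q}\Capa(\Omega)^2 .$$
So the nonincreasing function $a(s)=\limsup_j\Capa\{v_j<-s\}^{1/n}$ satisfies
$$\tau\,a(s+\tau)\leq A\,a(s)^2$$
for some constant $A$. Also $a(s)\to0$ as $s\to\infty$, because $\int_{\{v_j<-s\}}F_j\,dV\to0$ uniformly in $j$. Choose $s_0$ with $a(s_0)\leq1/(2A)$, and put $s_{k+1}=s_k+2^{-k}$. By induction $a(s_k)\leq2^{-k}/(2A)$, so $a(s_0+2)=0$. Thus the volume of $\{v_j<-s_0-2\}$ tends to $0$, which proves the claim.

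We now use the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}: if psh functions converge in $L^1_{loc}$ to a locally bounded one, then for every $p'>0$ the exponentials of $-p'$ times these functions converge in $L^1_{loc}$. Together with H\"older's inequality, it shows that $\int e^{-2\varphi_j}d\mu_0$ is bounded. Lemma \ref{smooth} completes the proof.
\end{proof}

\begin{pro}\label{gap}
Put $\delta=\delta_0/2$. There is $\varepsilon>0$ such that $d(S_3\varphi)\neq\delta$ for every $\varphi\in S_1(\cP)$ with $H(\varphi)<H_{\min}+\varepsilon$.
\end{pro}

\begin{proof}
Otherwise there are solutions $\psi^j$ with $\psi^j_0\in S_1(\cP)$, $H(\psi^j_0)\to H_{\min}$ and $d(\psi^j_3)=\delta$. Acting by $G$ and adding multiples of $e^t$, we may assume that $\|\psi^j_3-\chi\|\leq2\delta$.

By Proposition \ref{mono}, $H(\psi^j_t)\to H_{\min}$ uniformly for $t\geq0$. Since $L(\psi^j_3)$ is bounded, \eqref{dL} shows that $L(\psi^j_0)$ is bounded. Lemma \ref{back}, with $T=3$ and $p(t)=(1-e^{t-4})^{-1}$, shows that $\int e^{-p(0)\psi^j_0}d\mu_0$ is bounded, and $p(0)>1$. So by Lemma \ref{bdd} we may assume that the $\psi^j_1$ are uniformly bounded.

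By Lemma \ref{compact}, a subsequence of $\psi^j$ converges to a solution $\psi$ on $(1,\infty)$ with $H(\psi_t)\equiv H_{\min}$, and $\psi^j_3\to\psi_3$ uniformly. In particular $d(\psi_3)=\delta$. By Proposition \ref{mono}, $\psi_a$ is a soliton for some $a\in(2,3)$. By Lemma \ref{orbit}, for $t\geq a$ the function $\psi_t$ lies in the orbit of $\psi_a$ up to a constant. Hence $d(\psi_{3+T_1})=d(\psi_3)=\delta$, which contradicts \eqref{dcontr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{sing} and a shift of time, it suffices to treat $\varphi\in\cP$. Put $\varphi_s=(1-s)\chi+s\varphi$ for $s\in[0,1]$. For fixed $t\geq1$, the map $s\mapsto S_t\varphi_s$ is continuous in the sup norm, and $s\mapsto H(S_t\varphi_s)$ is continuous by Lemma \ref{compact}. For fixed $s$, $H(S_t\varphi_s)$ decreases to $H_{\min}$ by Theorem \ref{entropy}. By Dini's theorem there is $T\geq1$ such that
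$$H(S_T\varphi_s)<H_{\min}+\varepsilon\qquad\text{for all }s\in[0,1],$$
where $\varepsilon$ is given by Proposition \ref{gap}. The continuous function $s\mapsto d(S_{T+3}\varphi_s)$ vanishes at $s=0$ and never takes the value $\delta$. Therefore $d(S_{T+3}\varphi)<\delta$.

By Theorem \ref{local} there is $g\in G$ with $\|S_{T+3+t}\varphi-S_t(\chi^g)\|_*\leq Ce^{-\lambda t}$. Put $\chi_\infty=\chi^{\sigma_{-T-3}\,g}$. This is a soliton, it is K\"ahler-Einstein if $\chi$ is, and $S_{T+3}\chi_\infty=\chi^g$. From now on, let $\sigma_t$ and $\tilde S_t$ refer to $\chi_\infty$. We have proved that
$$\|\tilde S_t\varphi-\chi_\infty\|_*\leq Ce^{-\lambda t},$$
which is the first estimate of the theorem.

Given $t\geq1$, choose $c$ so that $\varphi'=\tilde S_{t-1}\varphi+c$ satisfies $\|\varphi'-\chi_\infty\|\leq Ce^{-\lambda t}$. The potentials $\varphi'$ are bounded independently of $t$. By \eqref{e1} and \eqref{uH}, the Ricci potential of $S_1\varphi'$ is bounded independently of $t$, and hence so is $u_{\psi_t}$. For $s\in[\frac12,1]$, the function $\tilde S_s\varphi'-\chi_\infty$ has norm at most $Ce^{-\lambda t}$ and solves \eqref{diff}. By \eqref{e2} and \eqref{e4}, this linear equation is uniformly parabolic on compact subsets of $\Xo$, with coefficients bounded in every $C^k$ independently of $t$. The interior Schauder estimates at $s=1$ give the $C^k$ estimate.
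\end{proof}

\begin{rem}
If $\int e^{-p\varphi}d\mu_0<\infty$ for all $p$, then by Lemma \ref{smooth} the flow is bounded on $X$ and smooth on $\Xo$ for all $t>0$, and $t_0$ in Theorem \ref{main} can be any positive number.
\end{rem}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{poin}]
Write $\omega=\omega_\varphi$ and $\mu=\mu_\varphi$, so that $\Ric(\mu)=\omega$ on $\Xo$. We may assume that $f\neq0$ and $\int|\partial f|^2d\mu<\infty$. Since $\Xo$ is a smooth Zariski open subset of a projective variety, it carries a complete K\"ahler metric \cite{Dem1}. Adding $\omega$ to it, we obtain a complete K\"ahler metric $\hat\omega\geq\omega$.

Consider the $L^2$ complex of $\bar\partial$ on $(0,q)$-forms defined by $\hat\omega$ and $\mu$. For a $(0,1)$-form $\alpha$, let $\xi$ be the $(1,0)$-vector field dual to $\alpha$ with respect to $\hat\omega$. Then $\bar\partial^*\alpha=-\operatorname{div}_\mu\xi$, and the Bochner-Kodaira formula gives
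\begin{equation}\tag{A.1}
\int|\xi|^2_\omega\,d\mu+\int|\bar\partial\xi|^2_{\hat\omega}\,d\mu\leq\int|\bar\partial\alpha|^2_{\hat\omega}\,d\mu+\int|\bar\partial^*\alpha|^2d\mu .
\end{equation}
This is an equality when $\alpha$ is smooth with compact support. By completeness, the inequality holds for all $\alpha$ in the domains of both $\bar\partial$ and $\bar\partial^*$.

Locally on $X_{reg}$, $\mu$ dominates a multiple of Lebesgue measure. So a holomorphic function in $L^2(\Xo,\mu)$ extends to $X_{reg}$, then to $X$ by normality, and is constant. Hence $f$ is orthogonal to $\ker\bar\partial$, and $f=\lim\bar\partial^*\alpha_k$ in $L^2(\mu)$ for some forms $\alpha_k$. Projecting onto $\ker\bar\partial$ does not change $\bar\partial^*\alpha_k$, so we may assume $\bar\partial\alpha_k=0$. Let $\xi_k$ be dual to $\alpha_k$. Since $\hat\omega\geq\omega$, the function $f$ is in the domain of $\bar\partial$, and
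$$\int f^2d\mu=\lim_k\int\langle\bar\partial f,\alpha_k\rangle_{\hat\omega}\,d\mu=\lim_k\int\langle\nabla f,\xi_k\rangle_\omega\,d\mu .$$
By (A.1), $\limsup\int|\xi_k|^2_\omega d\mu\leq\int f^2d\mu$. The Cauchy-Schwarz inequality now gives the Poincar\'e inequality.

Suppose that equality holds. Expanding $\int|\xi_k-\nabla f|_\omega^2d\mu$ shows that $\xi_k\to\nabla f$ in $L^2(\omega,\mu)$. Then (A.1) gives $\bar\partial\xi_k\to0$ in $L^2$. So $\xi=\nabla f$ is holomorphic on $\Xo$, and $\operatorname{div}_\mu\xi=-f$.

By \eqref{e2}, locally on $U$ the metric $\omega$ dominates a multiple of $\omega_0$. So $\xi$ is locally square integrable on $U$ for a smooth metric, and extends holomorphically to $U$. Near a point of $U\cap\operatorname{Supp}D$, choose coordinates with $D=a\{z_1=0\}$, $a>0$. Then $\mu$ has density $|z_1|^{-2a}e^{-\phi}$, where $\phi$ is bounded and psh, and
$$-f=\sum_i\partial_i\xi^i-\xi(\phi)-a\,\frac{\xi^1}{z_1}.$$
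The gradient of a bounded psh function is locally in $L^2$. Hence $\xi^1/z_1$ is locally in $L^2$, which forces $\xi^1=0$ on $\{z_1=0\}$. Finally, $X$ is normal and $X\setminus U$ has codimension at least $2$, so $\xi$ extends to a holomorphic vector field on $X$. It is tangent to every component of $D$, and so $Z_f\in\Lie G$.
\end{proof}

\end{document}
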